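\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\Ham}{\operatorname{Ham}}
\newcommand{\tHam}{\widetilde{\operatorname{Ham}}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\dft}{\operatorname{def}}

\begin{document}

\begin{center}
{\LARGE\bf Symplectic tori and K3 surfaces\\[2mm]
without Calabi quasimorphisms}

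\bigskip
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
A Calabi quasimorphism is a quasimorphism on the group of Hamiltonian diffeomorphisms, or on its universal cover, which agrees with the Calabi homomorphism on displaceable open sets. Consider a torus of dimension at least four or a K3 surface, with a K\"ahler-type symplectic form whose class is not proportional to a rational one. We prove that it has no Calabi quasimorphism, continuous or not. This gives a negative answer to the question whether these quasimorphisms, introduced by Entov and Polterovich, exist on every closed symplectic manifold. We bound the defect from below for forms admitting a fibration by very small symplectic tori. We then transfer the bound to all irrational forms by a method of Entov and Verbitsky based on Ratner's theorem. In the K3 case the main step is to displace the nodal fibers of an elliptic fibration.
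\end{abstract}

{\small\tableofcontents}

\section{Main results}\label{s:main}

Let $(M^{2n},\omega)$ be a closed connected symplectic manifold, and set $\Vol(\omega):=\int_M\omega^n$. A {\bf Hamiltonian} is a smooth function $H:M\times[0,1]\to\R$. Its flow $\phi_H^t$ defines an element $\phi_H$ of the universal cover $\tHam(M,\omega)$ of the group of Hamiltonian diffeomorphisms. We say that $H$ is {\bf supported in} an open set $U$ if $\supp H\subset U\times[0,1]$. A subset of $M$ is {\bf displaceable} if some Hamiltonian diffeomorphism moves its closure off itself.

A real-valued function $\mu$ on a group is a {\bf quasimorphism} if its {\bf defect}
\[
\dft(\mu):=\sup_{f,g}|\mu(fg)-\mu(f)-\mu(g)|
\]
is finite. A {\bf Calabi quasimorphism} for $(M,\omega)$ is a quasimorphism $\mu$ on $\tHam(M,\omega)$ such that
\begin{equation}\label{e:calabi}
\mu(\phi_H)=\int_0^1\!\!\int_M H_t\,\omega^n\,dt
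\end{equation}
whenever $H$ is supported in a displaceable open set on which $\omega$ is exact.

A symplectic form is of {\bf K\"ahler type} if it is K\"ahler for some integrable complex structure. It is {\bf irrational} if its cohomology class is not a real multiple of a rational class.

Two comments on these definitions:

\medskip\noindent
- Our notion of a Calabi quasimorphism is deliberately weak. One usually asks in addition that \eqref{e:calabi} hold for all displaceable open sets, that $\mu$ be homogeneous, or that it be Lipschitz in Hofer's metric. We assume none of this. A Calabi quasimorphism on $\Ham(M,\omega)$ itself, as in \cite{EP1}, pulls back to one in our sense.

\medskip\noindent
- Linear symplectic forms on $\T^{2n}=\R^{2n}/\Z^{2n}$ are of K\"ahler type. For $n\geq2$, the product of two area forms of total areas $1$ and $\sqrt2$ on $\T^2\times\T^2$ is the simplest irrational example. In general, irrationality excludes only countably many lines in $H^2(M;\R)$.

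\begin{theorem}\label{t:main}
Let $M$ be a torus $\T^{2n}$, $n\geq2$, or the smooth four-manifold of a K3 surface, and let $\omega$ be an irrational K\"ahler-type form on $M$.

Then $(M,\omega)$ has no Calabi quasimorphism.
\end{theorem}

The proof is completed in Section~\ref{s:proof}.

Calabi quasimorphisms were introduced by Entov and Polterovich \cite{EP1}, who constructed them on monotone manifolds with semisimple quantum homology, such as $\C P^n$. The construction was later extended to manifolds whose (possibly deformed) quantum homology has a field as a direct summand \cite{Os,EP3,U1,FOOO}. These include toric manifolds and point blow-ups. Further examples arise by symplectic reduction \cite{Bo}. Py \cite{Py1,Py2} found Calabi quasimorphisms on all surfaces of positive genus, which shows that a field summand is not necessary. His example on $\T^2$ also shows that Theorem~\ref{t:main} fails for $n=1$.

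Weaker objects exist on every closed symplectic manifold. These are the partial Calabi quasimorphisms (see \cite{EP2,E}) and Shelukhin's quasimorphism \cite{Sh}, which does not satisfy \eqref{e:calabi}. Whether genuine Calabi quasimorphisms always exist has remained open, already for the four-torus; see the survey \cite{E} and the book \cite{PR} for the existence problem. To our knowledge, Theorem~\ref{t:main} provides the first closed symplectic manifolds that have none. It also leads to simply connected examples in every even dimension $\geq4$.

\begin{corollary}\label{c:product}
The product of a manifold $(M,\omega)$ as in Theorem~\ref{t:main} with finitely many two-spheres of arbitrary areas has no Calabi quasimorphism.
\end{corollary}

A homogeneous Calabi quasimorphism of the kind produced by Floer theory defines a symplectic quasi-state $\zeta$ \cite{EP2}. Entov, Polterovich and Zapolsky \cite{EPZ} proved that it satisfies
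\begin{equation}\label{e:epz}
|\zeta(f+g)-\zeta(f)-\zeta(g)|\leq C\sqrt{\|\{f,g\}\|}
\end{equation}
for some constant $C$, where $\|\cdot\|$ is the uniform norm. On our manifolds such functionals do not exist either, whether or not they come from quasimorphisms.

\begin{theorem}\label{t:pb}
Let $(M,\omega)$ be as in Theorem~\ref{t:main}.

\smallskip\noindent
(A) There is a number $k$, depending only on the smooth manifold $M$, such that for every $\varepsilon>0$ one can find a partition of unity $f_1,\ldots,f_k$ on $M$ with displaceable supports and with $\|\{f_i,f_j\}\|<\varepsilon$ for all $i,j$.

\smallskip\noindent
(B) There is no functional $\zeta:C^\infty(M)\to\R$ with $\zeta(1)=1$ which vanishes on functions with displaceable support and satisfies \eqref{e:epz}.
\end{theorem}

Corollary~\ref{c:product} and Theorem~\ref{t:pb} are also proved in Section~\ref{s:proof}. The closest earlier negative result we know of is due to Dickstein and Zapolsky \cite{DZ}. They showed that one particular construction, due to Aarnes, gives no non-linear symplectic quasi-states in dimension $\geq4$.

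Our strategy comes from the work of Entov and Verbitsky on Maslov-zero Lagrangian tori \cite{EV2}, which builds on \cite{EV1,V}. Suppose that a property of symplectic forms is open and invariant under diffeomorphisms. By Ratner's theorem, irrational K\"ahler-type forms have dense orbits. So if one K\"ahler-type form has the property, then all irrational ones of the same volume have it.

There is no evident reason for the non-existence of a quasimorphism to be an open property. We use instead the existence of a relation in $\tHam(M,\omega)$ that forces the defect to exceed a given number. This property is open. We verify it, for arbitrarily large numbers, on a family of forms for which a torus fibration collapses. A single irrational form then inherits all these bounds at once.

\begin{remark}
We do not settle the case of rational forms, including the standard form on $\T^4$. For the rational members of the family in Proposition~\ref{p:special} we obtain only a lower bound on the defect. Nor do we exclude symplectic quasi-states that violate \eqref{e:epz}.
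\end{remark}

\begin{remark}
The displacement energies of the supports in Theorem~\ref{t:pb} are not controlled as $\varepsilon\to0$. Thus the theorem does not contradict Polterovich's Poisson bracket conjecture \cite{P}, whose lower bound involves these energies. Another invariant known to become infinite for suitable irrational forms is the Hofer--Zehnder capacity, by results of Zehnder \cite{Z} and Usher \cite{U2}.
\end{remark}

We now state the intermediate results. Hamiltonians form a group under the operation
\[
(H\# K)_t:=H_t+K_t\circ(\phi_H^t)^{-1},
\]
and $\phi^t_{H\#K}=\phi_H^t\phi_K^t$.

\begin{definition}\label{d:kappa}
An open set $U\subset M$ is {\bf small} if it is displaceable and the map $H_2(U;\R)\to H_2(M;\R)$ is zero.

Let $\kappa(\omega)\in[0,\infty]$ be the supremum of the ratios $T/k$ over all identities
\begin{equation}\label{e:relation}
H_1\#\cdots\#H_k=T
\end{equation}
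in which $T$ is a constant and each $H_j$ is supported in a small set.

Let $\nu_k(\omega)\in[0,\infty]$ be the infimum of $\max_{i,j}\|\{f_i,f_j\}\|$ over all partitions of unity $f_1,\ldots,f_k$ with displaceable supports.
\end{definition}

Every closed 2-form on $M$ is exact on a small set. This is what will allow us to vary $\omega$.

\begin{proposition}\label{p:special}
Let $M^{2n}$ be a torus, $n\geq2$, or a K3 surface.

Then there are constants $k,c_0,C_0>0$ and, for all large $N\in\R$, K\"ahler-type forms $\omega_N$ on $M$ such that
\[
0<\Vol(\omega_N)\leq C_0N^{n-1},\qquad
\kappa(\omega_N)\geq c_0N,\qquad
\nu_k(\omega_N)\leq C_0/N.
\]
\end{proposition}

The torus case is treated in Section~\ref{s:torus} and the K3 case in Section~\ref{s:k3}. The latter depends on the following statement, which applies to singular as well as smooth fibers.

\begin{proposition}\label{p:displace}
Let $\sigma$ be the Fubini--Study form of area $1$ on $\C P^1$. There exist an elliptic K3 surface $\pi:M\to\C P^1$, with a section and with $24$ nodal singular fibers, and a K\"ahler form $\theta$ on $M$, with the following property.

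Every point of $\C P^1$ has a neighborhood $D^+$ such that $\pi^{-1}(D^+)$ is displaceable in $(M,\theta+N\pi^*\sigma)$ for all large $N$.
\end{proposition}

This is proved in Section~\ref{s:displace}.

\section{Factorizations of constant Hamiltonians}\label{s:fact}

We will repeatedly use one consequence of the definition of $\#$. For Hamiltonians $0=G_0,G_1,\ldots,G_k$ and $H_1,\ldots,H_k$, the identities $G_j=H_1\#\cdots\#H_j$ hold for all $j$ if and only if
\begin{equation}\label{e:telescope}
(H_j)_t=(G_j-G_{j-1})_t\circ\phi^t_{G_{j-1}},\qquad j=1,\ldots,k.
\end{equation}

\subsection{The defect and the dependence on the form}

\begin{lemma}\label{l:defect}
Every Calabi quasimorphism $\mu$ for $(M,\omega)$ satisfies
\[
\dft(\mu)\geq\kappa(\omega)\Vol(\omega).
\]
\end{lemma}

\begin{proof}
Denote the right-hand side of \eqref{e:calabi} by $I(H)$. Hamiltonian flows preserve $\omega^n$, so $I(H\#K)=I(H)+I(K)$. Given an identity \eqref{e:relation}, we may apply \eqref{e:calabi} to each factor, and we get
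\[
\sum_{j=1}^k\mu(\phi_{H_j})=\sum_{j=1}^kI(H_j)=T\Vol(\omega).
\]
On the other hand, a constant generates the trivial flow, so $\phi_{H_1}\cdots\phi_{H_k}=1$. Also $\mu(1)=0$, by \eqref{e:calabi} with $H=0$. Hence the sum above is at most $(k-1)\dft(\mu)$.
\end{proof}

\begin{lemma}\label{l:semi}
The functions $\kappa$ and $\nu_k$ on the space of symplectic forms on $M$ have the following properties.

\smallskip\noindent
(A) They are invariant under diffeomorphisms. For $s>0$ one has $\kappa(s\omega)=s\kappa(\omega)$ and $\nu_k(s\omega)=s^{-1}\nu_k(\omega)$.

\smallskip\noindent
(B) In the $C^\infty$-topology, $\kappa$ is lower semicontinuous and $\nu_k$ is upper semicontinuous.
\end{lemma}

\begin{proof}
Invariance is clear. The flow of $sH$ for $s\omega$ is the flow of $H$ for $\omega$, and the Poisson bracket of $s\omega$ is $s^{-1}$ times that of $\omega$. This gives (A).

The flow of a fixed Hamiltonian depends continuously on the symplectic form. Therefore a set that is displaceable, or small, for $\omega$ remains so for all $\omega'$ near $\omega$. The brackets of fixed functions also depend continuously on the form, which proves (B) for $\nu_k$.

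Now take an identity \eqref{e:relation} for $\omega$, with $H_j$ supported in a small set $U_j$. Let $G_j:=H_1\#\cdots\#H_j$, so that $G_k=T$. Keep the functions $G_j$ fixed, and define $H_j'$ by \eqref{e:telescope} using the flows of $\omega'$. Then the product of $H_1',\ldots,H_k'$ with respect to $\omega'$ is again $T$. If $\omega'$ is close to $\omega$, the support of $H_j'$ is close to the compact set $\supp H_j$, so $H_j'$ is still supported in $U_j$. Thus $\kappa(\omega')\geq T/k$.
\end{proof}

\subsection{Lifting and splitting}\label{ss:lift}

Let $(B,\sigma)$ be a closed symplectic manifold. Fix an open cover $D_1,\ldots,D_k$ of $B$ and a partition of unity $\rho_1,\ldots,\rho_k$ with $\supp\rho_j\subset D_j$. For $c>0$ put
\[
g_j:=c(\rho_1+\cdots+\rho_j),\qquad
(h_j)_t:=c\rho_j\circ\phi^t_{g_{j-1}},
\]
where $g_0=0$. Fix $c$ so small that each $h_j$ is supported in $D_j$. By \eqref{e:telescope}, $h_1\#\cdots\#h_k=c$. This is Banyaga's fragmentation procedure \cite{Ba} applied to a constant. The number $c$ depends only on the data on $B$.

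\begin{lemma}\label{l:lift}
Let $E\subset B$ be a closed, possibly empty, set near which all the $\rho_j$ are locally constant. Let $\pi:M\to B$ be a smooth map. Assume that locally over $B\setminus E$ it is the projection of a product with $\T^2$, in which
\[
\omega=N\sigma+du\wedge dv.
\]
Here $N>0$ is a constant and $u,v\in\R/\Z$ are the coordinates on $\T^2$. Put $H_j:=Nh_j\circ\pi$. Then:

\smallskip\noindent
(A) $H_j$ is supported in $\pi^{-1}(D_j)$. Its Hamiltonian vector field vanishes over $E$ and is annihilated by $du$ and $dv$ elsewhere.

\smallskip\noindent
(B) $H_1\#\cdots\#H_k=cN$.

\smallskip\noindent
(C) $\{\rho_i\circ\pi,\rho_j\circ\pi\}=N^{-1}\{\rho_i,\rho_j\}\circ\pi$.
\end{lemma}

\begin{proof}
Let $h$ be a function on $B$ which is locally constant near $E$, and let $Y$ be its Hamiltonian vector field. The Hamiltonian vector field of $Nh\circ\pi$ vanishes over a neighborhood of $E$, and equals $(Y,0)$ in the product charts. In particular, it projects to $Y$.

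This applies to $\rho_j$ and $g_j$. It also applies to $(h_j)_t$, since the flow of $g_{j-1}$ is the identity near $E$. Parts (A) and (C) follow. Moreover, the flow of $G_j:=Ng_j\circ\pi$ covers the flow of $g_j$. Hence $G_j$ and $H_j$ satisfy \eqref{e:telescope}, and (B) holds because $G_k=cN$.
\end{proof}

The sets $\pi^{-1}(D_j)$ contain symplectic tori and so are never small. The next lemma will be used to cut each $H_j$ into two pieces.

\begin{lemma}\label{l:split}
Let $H$ be supported in an open set $U$, and let $\chi:U\to\R$ be a smooth function with $\{\chi,H_t\}=0$ for all $t$. Let $U',U''\subset U$ be open sets containing the supports, taken in $U$, of $\chi$ and of $1-\chi$ respectively.

Then $H=H'\#H''$, with $H'$ supported in $U'$ and $H''$ supported in $U''$.
\end{lemma}

\begin{proof}
Put $H':=\chi H$ and $H''_t:=\big((1-\chi)H_t\big)\circ\phi^t_{H'}$. Then $H=H'\#H''$, and $H'$ is supported in $U'$. Since $\{\chi,\chi H_t\}=0$, the flow of $H'$ preserves both $U$ and $\chi$. It therefore preserves the support of $1-\chi$, so $H''$ is supported in $U''$.
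\end{proof}

\section{Split forms on tori -- proof of Proposition~\ref{p:special} in the torus case}\label{s:torus}

Write $\T^{2n}=B\times\T^2$, where $B=\T^{2n-2}$ carries the standard form $\sigma$, and let $\pi$ be the projection to $B$. The form
\[
\omega_N:=N\sigma+du\wedge dv
\]
is of K\"ahler type, and $\Vol(\omega_N)=n!\,N^{n-1}$.

Since $n\geq2$, we can cover $B$ by displaceable open balls $D_1,\ldots,D_k$. The sets $D_j\times\T^2$ are then displaceable for every $N$. Choose $\rho_j$ and $c$ as in Section~\ref{ss:lift} and apply Lemma~\ref{l:lift} with $E=\emptyset$. Part (C) gives $\nu_k(\omega_N)\leq C_0/N$ for a suitable $C_0$.

Let $\chi_0:\R/\Z\to[0,1]$ be equal to $1$ near $0$ and to $0$ near $1/2$. By part (A), the function $\chi:=\chi_0(v)$ Poisson commutes with each $H_j$. By Lemma~\ref{l:split}, $H_j$ is a product of two Hamiltonians supported in
\[
D_j\times\{v\neq1/2\}\quad\text{and}\quad D_j\times\{v\neq0\}.
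\]
Both sets are displaceable and homotopy equivalent to a circle, so they are small. Part (B) now gives $\kappa(\omega_N)\geq cN/(2k)$. \qed

\section{Displacing the fibers of an elliptic K3 surface}\label{s:displace}

The flow of a function pulled back from the base fixes the nodes of the singular fibers, so it cannot displace these fibers. We deform the fibration instead. A cuspidal fiber splits into two nodal ones, and a loop of such splittings exchanges them. This loop is classical in the theory of elliptic surfaces. What matters here is that the {\it surface} stays smooth when the two fibers collide, so the symplectic monodromy of the loop is Hamiltonian.

\subsection{A family of Weierstrass surfaces}\label{ss:family}

Let $B=\C P^1$, with affine coordinate $z$. For $a\in\C$, $|a|\leq1/4$, consider the Weierstrass surface
\begin{equation}\label{e:weier}
X_a:\qquad y^2=x^3-3ax+2(z^{12}-1),
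\end{equation}
where $x$ and $y$ take values in $\mathcal O(4)$ and $\mathcal O(6)$. It lies in the $\C P^2$-bundle $P\to B$ that compactifies $\mathcal O(4)\oplus\mathcal O(6)$. The points at infinity of the cubics form the zero section.

The fiber over $z=\infty$ is the smooth cubic $y^2=x^3+2$. The singular points of the other fibers are given by
\begin{equation}\label{e:crit}
y=0,\qquad x^2=a,\qquad z^{12}=1+x^3.
\end{equation}
At such a point $z\neq0$, so the $z$-derivative of \eqref{e:weier} does not vanish. Hence all the $X_a$, including $X_0$, are smooth. They are K3 surfaces, as is any smooth Weierstrass surface with these degrees \cite[Ch.~11]{H}. For $a\neq0$ there are $24$ singular fibers, each a cubic with one node.

Put $M:=X_{1/4}$, with projection $\pi:M\to B$ and complex structure $J$. Choose a K\"ahler form $\Theta$ on $P$ that is invariant under $y\mapsto-y$ and gives area $1$ to the fibers of $\pi$. Set
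\[
\theta:=\Theta|_M,\qquad \Omega_N:=\theta+N\pi^*\sigma.
\]

By Ehresmann's theorem, there are diffeomorphisms $M\to X_a$ that depend smoothly on $a$ and give the identity for $a=1/4$. Pull back the complex structure, the projection and the restriction of $\Theta$ along the loop $a(t)=\frac14e^{2\pi it}$, $0\leq t\leq1$. We obtain a loop $(J_t,\pi_t,\theta_t)$ of structures on $M$, based at $(J,\pi,\theta)$. For $N\geq0$ the forms
\[
\Omega_{t,N}:=\theta_t+N\pi_t^*\sigma
\]
are K\"ahler for $J_t$, and their class does not depend on $t$.

By \eqref{e:crit}, the critical points of $\pi_t$ move along $24$ smooth paths, on which $x=\pm\frac12e^{\pi it}$. The critical values are distinct at each time. Between $t=0$ and $t=1$ the number $z^{12}-1=x^3$ changes sign. Therefore {\it no critical value returns to its initial position.}

\begin{lemma}\label{l:ham}
Let $\psi_t$ be an isotopy of $M$ with $\psi_0=\mathrm{id}$ and $\psi_t^*\Omega_{t,N}=\Omega_N$. Then $\psi_1\in\Ham(M,\Omega_N)$.
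\end{lemma}

\begin{proof}
The loop $\Omega_{t,N}$ bounds a smooth disc of cohomologous symplectic forms, parametrized by $|a|\leq1/4$. Apply Moser's method \cite{Mo} along the segments from $1/4$ to $a$. We get diffeomorphisms $f_a$, smooth in $a$, with $f_{1/4}=\mathrm{id}$ and $f_{a(t)}^*\Omega_{t,N}=\Omega_N$. Then $f_{a(t)}^{-1}\psi_t$ is a path of symplectomorphisms of $\Omega_N$ from the identity to $\psi_1$. It is Hamiltonian because $H^1(M;\R)=0$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:displace}}

Fix $b\in B$. We will find $\psi_t$ as in Lemma~\ref{l:ham} which nearly covers an isotopy of $B$ that moves $b$ and does not depend on $N$. A dot denotes the derivative in $t$.

\medskip\noindent
{\sl The isotopy of the base.}
Choose a Hamiltonian isotopy $\varphi_t$ of $(B,\sigma)$ that carries each critical value along its path. It is obtained by cutting off local Hamiltonians near the $24$ moving points. We can arrange that $\varphi_1(b)\neq b$. This is automatic if $b$ is a critical value. Otherwise, if necessary, precompose $\varphi_t$ with a Hamiltonian isotopy supported near $b$.

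Fix an open disc $D^+\ni b$ whose closure is at distance $\delta>0$ from its image under $\varphi_1$. Let $Y_t$ be the vector field of $\varphi_t$.

\medskip\noindent
{\sl An approximate lift.}
If $p(t)$ is a path of critical points, then $d\pi_t=0$ at $p(t)$, and so
\[
\dot\pi_t(p(t))=\frac{d}{dt}\big(\pi_t(p(t))\big)=Y_t\big(\pi_t(p(t))\big).
\]
Thus the section $Y_t\circ\pi_t-\dot\pi_t$ of $\pi_t^*TB$ vanishes at the critical points. Elsewhere $d\pi_t$ is onto, so this section lifts to a vector field there. Given $\eta>0$, cut off the lift sufficiently close to the critical points. We get a smooth time-dependent vector field $W_t$ on $M$, independent of $N$, such that
\[
e_t:=\dot\pi_t+d\pi_t(W_t)-Y_t\circ\pi_t
\quad\text{satisfies}\quad |e_t|\leq\eta .
\]

\medskip\noindent
{\sl The correction.}
Choose a smooth family of 1-forms $\alpha_t$ with $d\alpha_t=\dot\theta_t$. By Cartan's formula,
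\[
\dot\Omega_{t,N}=d\big(\alpha_t+N\sigma(\dot\pi_t,d\pi_t\,\cdot\,)\big).
\]
Define a vector field $R_t$ by
\begin{equation}\label{e:R}
\iota_{R_t}\Omega_{t,N}=-\alpha_t-\iota_{W_t}\theta_t-N\sigma(e_t,d\pi_t\,\cdot\,).
\end{equation}
Then
\[
\iota_{W_t+R_t}\Omega_{t,N}
=-\alpha_t-N\sigma(\dot\pi_t,d\pi_t\,\cdot\,)+N\pi_t^*(\iota_{Y_t}\sigma).
\]
The last term is closed. Hence the flow $\psi_t$ of $W_t+R_t$ satisfies $\psi_t^*\Omega_{t,N}=\Omega_N$, and $\psi_1$ is Hamiltonian by Lemma~\ref{l:ham}.

\medskip\noindent
{\sl The estimate.}
The K\"ahler metric of $\Omega_{t,N}$ is
\[
|\xi|_N^2=\theta_t(\xi,J_t\xi)+N|d\pi_t(\xi)|^2.
\]
Evaluating \eqref{e:R} on $J_tR_t$ gives
\[
|R_t|_N^2\leq C_\eta|R_t|_N+N\eta\,|d\pi_t(R_t)|
\leq\big(C_\eta+\eta\sqrt N\big)|R_t|_N .
\]
Here $C_\eta$ is a bound for $\alpha_t+\iota_{W_t}\theta_t$ in the metric of $\theta_t$, so it does not depend on $N$. It follows that
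\[
|d\pi_t(R_t)|\leq N^{-1/2}|R_t|_N\leq C_\eta N^{-1/2}+\eta .
\]

For $m\in M$, the curve $\gamma(t):=\pi_t(\psi_t(m))$ has velocity $Y_t(\gamma)+e_t+d\pi_t(R_t)$. So the speed of the curve $\varphi_t^{-1}(\gamma(t))$ is bounded by a constant multiple of $2\eta+C_\eta N^{-1/2}$. Therefore
\[
\dist\big(\pi(\psi_1(m)),\varphi_1(\pi(m))\big)\leq L\big(2\eta+C_\eta N^{-1/2}\big),
\]
where $L$ depends only on the isotopy $\varphi_t$.

Take $\eta=\delta/(4L)$. For all large $N$ the right-hand side is less than $\delta$, and then $\psi_1$ displaces $\pi^{-1}(D^+)$. \qed

\section{Fiberwise flat forms -- proof of Proposition~\ref{p:special} in the K3 case}\label{s:k3}

All K3 surfaces are diffeomorphic, so we may work with the surface $M$ of Section~\ref{ss:family}. Denote by $\Delta\subset B$ the set of critical values of $\pi$, by $S$ the zero section and by $F$ a smooth fiber.

For each $b\in B$ take an open disc centered at $b$ whose closure lies in the neighborhood $D^+$ of Proposition~\ref{p:displace} and meets $\Delta$ at most in $b$. Extract a finite subcover $D_1,\ldots,D_k$, and choose $\rho_j$ and $c$ as in Section~\ref{ss:lift}.

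Each point of $\Delta$ is the center of one of the discs and lies outside the closures of the others. Around it choose a smaller closed disc that also avoids those closures. Let $E$ be the union of these $24$ smaller discs. Then all the $\rho_j$ are locally constant near $E$.

\subsection{Making the form a product away from $E$}

We combine the semi-flat form of an elliptic fibration (compare \cite{GW}) with Thurston's device of adding a large multiple of a form on the base \cite{Th}.

With $S$ as the origin, $M^\circ:=\pi^{-1}(B\setminus\Delta)$ is a bundle of Lie groups. A local basis of the period lattice gives coordinates $u,v\in\R/\Z$ on the fibers, with transition maps in $SL(2,\Z)$. Hence $\tau:=du\wedge dv$ is a closed form on $M^\circ$. It is positive on the fibers and gives them area $1$.

\begin{lemma}\label{l:flat}
For all large $N$ there is a K\"ahler-type form $\omega_N$, cohomologous to $\Omega_N$, such that:

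\smallskip\noindent
(A) $\omega_N=N\pi^*\sigma+\tau$ over $B\setminus E$;

\smallskip\noindent
(B) each $\pi^{-1}(D_j)$ is displaceable in $(M,\omega_N)$.
\end{lemma}

\begin{proof}
The surface $B\setminus\Delta$ is homotopy equivalent to a graph. Hence the kernel of the restriction map $H^2(M^\circ;\R)\to H^2(F;\R)$ is $H^1(B\setminus\Delta;R^1\pi_*\R)$. The involution $y\mapsto-y$ is the fiberwise inversion, so it acts on this kernel as $-1$. The class of $\tau-\theta$ lies in the kernel and is invariant under the involution. It is therefore zero, and $\tau=\theta+d\beta$ on $M^\circ$ for some 1-form $\beta$.

Let $\lambda:B\to[0,1]$ vanish near $\Delta$ and equal $1$ outside $E$. The form $\beta':=(\lambda\circ\pi)\beta$ extends by zero to $M$. Put
\[
\omega_{s,N}:=\theta+s\,d\beta'+N\pi^*\sigma\quad(0\leq s\leq1),
\qquad \omega_N:=\omega_{1,N}.
\]
Then (A) holds.

On a smooth fiber, $\theta+s\,d\beta'$ restricts to a convex combination of $\theta$ and $\tau$. Near a singular fiber it equals $\theta$. Thus $(\theta+s\,d\beta')(\xi,J\xi)>0$ for every non-zero $\xi\in\ker d\pi$. By compactness, there are $N_0$ and $c_1\in(0,1/2]$ such that
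\[
\omega_{s,N_0}(\xi,J\xi)\geq c_1\theta(\xi,J\xi)
\]
for all $s$ and all tangent vectors $\xi$. For $N\geq2N_0$ this gives
\begin{equation}\label{e:tame}
\omega_{s,N}(\xi,J\xi)\geq c_1|\xi|_N^2,
\end{equation}
where $|\cdot|_N$ is the metric of $\Omega_N$. In particular, these forms are symplectic.

Define $V_s$ by $\iota_{V_s}\omega_{s,N}=-\beta'$. The time-one map $f_N$ of $V_s$ satisfies $f_N^*\omega_N=\Omega_N$, so $\omega_N$ is of K\"ahler type. By \eqref{e:tame}, $|V_s|_N$ is bounded independently of $N$, and hence $|d\pi(V_s)|=O(N^{-1/2})$. Thus $\pi\circ f_N$ tends uniformly to $\pi$. For large $N$, the map $f_N^{-1}$ therefore sends $\pi^{-1}(\overline{D_j})$ into the corresponding set $\pi^{-1}(D^+)$. Now (B) follows from Proposition~\ref{p:displace}.
\end{proof}

We may now apply Lemma~\ref{l:lift} to $(M,\omega_N)$. Let $H_1,\ldots,H_k$ be the Hamiltonians it provides.

\subsection{Passing to small sets}

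\begin{lemma}\label{l:small}
Each $H_j$ is a product of two Hamiltonians supported in small sets.
\end{lemma}

\begin{proof}
Write $D:=D_j$ and $U:=\pi^{-1}(D)$. All subsets of $U$ are displaceable by Lemma~\ref{l:flat}. If $D$ contains no critical value, then $U=D\times\T^2$ with the product form, and we split $H_j$ exactly as in Section~\ref{s:torus}.

Suppose that the center $b$ of $D$ is a critical value. Then $U$ deformation retracts to the nodal fiber, so $H_2(U;\R)$ is spanned by $[F]$. Since $S\cdot F=1$, every 2-cycle in $U\setminus S$ is zero in $H_2(U;\R)$. Hence $U'':=U\setminus S$ is small.

By the Picard--Lefschetz formula, we can choose the fiber coordinates so that the monodromy around $b$ is $(u,v)\mapsto(u\pm v,v)$. Then $v$ is a single-valued map from $\pi^{-1}(\overline D\setminus\{b\})$ to $\R/\Z$, and it vanishes on $S$. Let $D'$ be an open disc centered at $b$ whose closure lies in the interior of $E$. Put $A:=\overline D\setminus D'$ and
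\[
Z:=\big(S\cap\pi^{-1}(\overline D)\big)\cup\big(\{v=0\}\cap\pi^{-1}(A)\big).
\]

The set $Z$ is the union of a disc and of $A\times S^1$, glued along $A\times\{0\}$. Up to homotopy it is a torus with a disc attached along a non-separating circle. So $H_2(Z;\R)$ is spanned by the torus $\{v=0\}$ over a circle around $b$ in $D\setminus E$. Both $\tau$ and $\pi^*\sigma$ vanish on this torus, so its $\omega_N$-area is zero. Since $F$ has area $1$, the class of the torus in $H_2(U;\R)$ is zero.

Being a finite complex, $Z$ has an open neighborhood whose inclusion in $M$ is homotopic to a map into $Z$. By the previous paragraph, the intersection $U'$ of this neighborhood with $U$ is small.

It remains to construct a function $\chi$ as in Lemma~\ref{l:split}. Take smooth functions with values in $[0,1]$ as follows:

\smallskip\noindent
- $\ell$ on $D$, equal to $0$ near $\overline{D'}$ and to $1$ on $D\setminus E$;

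\smallskip\noindent
- $\chi_0$ on $\R/\Z$, equal to $1$ near $0$;

\smallskip\noindent
- $\chi_1$ on $M$, equal to $1$ near $S$.

\smallskip\noindent
Define, on $U$,
\[
\chi:=(\ell\circ\pi)\,\chi_0(v)+(1-\ell\circ\pi)\,\chi_1.
\]
This function equals $1$ near $S\cap U$, so the support of $1-\chi$ lies in $U''$. If $\chi_0$ and $\chi_1$ are supported close enough to $0$ and to $S$, the support of $\chi$ lies in $U'$.

Over $D\setminus E$ we have $\chi=\chi_0(v)$. Part (A) of Lemma~\ref{l:lift} therefore shows that $\chi$ Poisson commutes with $H_j$ on all of $U$. Lemma~\ref{l:split} gives the required factorization.
\end{proof}

By Lemma~\ref{l:small} and part (B) of Lemma~\ref{l:lift}, $\kappa(\omega_N)\geq cN/(2k)$. The functions $\rho_j\circ\pi$ have displaceable supports, so part (C) gives $\nu_k(\omega_N)\leq C_0/N$ for a suitable $C_0$. Finally,
\[
\Vol(\omega_N)=\Vol(\Omega_N)=2N+\Vol(\theta).
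\]
This proves Proposition~\ref{p:special} in the K3 case. \qed

\section{Proof of the main theorem}\label{s:proof}

Let $M$ be a torus $\T^{2n}$, $n\geq2$, or a K3 surface, with its standard orientation. Every K\"ahler-type form on a K3 surface induces this orientation. On a torus this can be arranged by a diffeomorphism.

Let $\mathcal S(M)$ be the set of K\"ahler-type forms with $\int_M\omega^n=1$, in the $C^\infty$-topology, and let $\Diff^+(M)$ be the group of orientation-preserving diffeomorphisms. We use the following theorem of Entov and Verbitsky.

\begin{claim}[\cite{EV1}; {\cite[Section 1 and Proposition 6.2]{EV2}}]\label{c:dense}
If $\omega\in\mathcal S(M)$ is irrational, then its $\Diff^+(M)$-orbit is dense in $\mathcal S(M)$. \qed
\end{claim}

\begin{remark}
Density on the level of cohomology comes from Ratner's orbit closure theorem \cite{R}, applied to the maximal connected subgroups $Sp(2n,\R)\subset SL(2n,\R)$ and $SO^+(2,19)\subset SO^+(3,19)$. For K3 surfaces, \cite{EV1} gives density in a connected component of $\mathcal S(M)$, and \cite{EV2} shows that diffeomorphisms permute the components transitively.
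\end{remark}

We can now prove Theorem~\ref{t:main} in a slightly sharper form.

\begin{theorem}\label{t:sharp}
Let $M$ be a torus $\T^{2n}$, $n\geq2$, or a K3 surface, and let $k$ be as in Proposition~\ref{p:special}. Let $\omega$ be an irrational K\"ahler-type form on $M$.

Then $\kappa(\omega)=\infty$ and $\nu_k(\omega)=0$. In particular, $(M,\omega)$ has no Calabi quasimorphism.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{t:sharp} and of Theorem~\ref{t:main}]
By part (A) of Lemma~\ref{l:semi}, we may assume that $\omega\in\mathcal S(M)$. Rescale the forms of Proposition~\ref{p:special} to
\[
\omega_N':=\Vol(\omega_N)^{-1/n}\,\omega_N\in\mathcal S(M).
\]
Then
\[
\kappa(\omega_N')\geq c_0C_0^{-1/n}N^{1/n},\qquad
\nu_k(\omega_N')\leq C_0^{1+1/n}N^{-1/n}.
\]

Fix $N$. By Claim~\ref{c:dense}, there are diffeomorphisms $f_i$ with $f_i^*\omega\to\omega_N'$. Lemma~\ref{l:semi} yields
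\[
\kappa(\omega)=\lim_i\kappa(f_i^*\omega)\geq\kappa(\omega_N'),\qquad
\nu_k(\omega)=\lim_i\nu_k(f_i^*\omega)\leq\nu_k(\omega_N').
\]
Letting $N\to\infty$, we get $\kappa(\omega)=\infty$ and $\nu_k(\omega)=0$. By Lemma~\ref{l:defect}, a Calabi quasimorphism for $(M,\omega)$ would have infinite defect, so none exists.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:product}]
Let $(M,\omega)$ be any closed symplectic manifold and let $\sigma$ be an area form on $S^2$. An identity \eqref{e:relation} on $M$ pulls back to $M\times S^2$, and its factors Poisson commute with all functions on $S^2$. Apply Lemma~\ref{l:split} with a function on $S^2$ equal to $1$ near one pole and to $0$ near the other.

A factor supported in $U\times S^2$, with $U$ small, splits into two factors supported in sets of the form $U\times(S^2\setminus\{\text{pole}\})$. These sets are small. Hence $\kappa(\omega\oplus\sigma)\geq\kappa(\omega)/2$. The corollary follows by induction from Theorem~\ref{t:sharp} and Lemma~\ref{l:defect}.
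\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:pb}]
Part (A) is the equality $\nu_k(\omega)=0$. Suppose that $\zeta$ is a functional as in (B), and take $f_1,\ldots,f_k$ as in (A). Apply \eqref{e:epz} to the pairs $(f_1+\cdots+f_{j-1},f_j)$ for $j=2,\ldots,k$. Since $\zeta(f_j)=0$ for all $j$, we obtain
\[
1=\zeta(f_1+\cdots+f_k)\leq Ck^{3/2}\sqrt\varepsilon .
\]
This is false for small $\varepsilon$, because $C$ and $k$ do not depend on $\varepsilon$.
\end{proof}

\end{document}
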